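\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tb}{{\tt tb}}
\newcommand{\slk}{{\tt sl}}
\newcommand{\ba}{\mathbf{a}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Examples}

\begin{document}

\title{Transverse knots of braid index three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We classify, up to transverse isotopy in the standard tight
$3$--sphere, all transverse realisations of every knot type of braid
index three. Apart from the closed $3$--braid and its stabilisations
there are only finitely many. They are explicit closed braids, in general
with more than three strands, indexed by edge paths in the Farey
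tessellation. After a single stabilisation the self-linking number becomes
a complete invariant. This determines which of these knot types are
transversely simple. Almost all alternating closed $3$--braids turn out to
have exponentially many realisations that do not destabilise.
\end{abstract}

\maketitle

\section{Introduction}
A knot type is called transversely simple if its transverse realisations
in the standard tight $3$--sphere $(S^3,\xi_0)$ are classified by the
self-linking number~$\slk$. Knots of braid index at most two are torus
knots, and these are transversely simple, see~\cite{etho01}. For braid
index three this fails: Birman and Menasco \cite{bime06b,bime08} showed that
a negative flype can change the transverse type of a closed $3$--braid.
Their theorem compares closed $3$--braids with one another. A transverse
realisation of such a knot type, however, need not be a closed
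$3$--braid or a stabilisation of one. With the help of knot Floer homology,
Chongchitmate and Ng \cite{chng13} found an example of this in the Perko
knot. Complete classifications in non-simple knot types are available for
some special families, notably cables of torus knots
\cite{etho05,elt12} and twist knots~\cite{env13}.

Here we give the transverse classification for all knot types of braid index
three. The method is to add the braid axis, realised as a Legendrian
unknot, and to study the resulting two-component link with convex surfaces,
as Ding and Geiges \cite{dige07} did for an unknot and one of its cables.
We show that the axis can be destabilised until its Thurston-Bennequin
invariant equals $-1$ or~$-2$, and that in the second case the outcome
is unique. Searching for destabilisations on the fibres of a fibration
is an idea from the treatment of the figure eight knot in~\cite{etho01},
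developed further in~\cite{comi20}. The case of an axis with $\tb=-1$ is a
transverse version of the description of Legendrian braids by Etnyre and
V\'ertesi~\cite{etve18}.

We use convex surface theory as presented in \cite{hond00}
and~\cite{etho01} without further comment. Two later results are
recalled where they are needed: Bin Tian's description of the relations
between bypass attachments~\cite{hoti22}, and the commutation theorem of
Dynnikov and Prasolov~\cite{dypr26}. The second of these enters only in the
proof of Theorem~\ref{thm:main}~(c).

\section{Transverse realisations of closed $3$--braids}
\label{section:main}
All knots are oriented. The closure $\widehat{\beta}$ of a braid $\beta$
with $m$ strands and exponent sum $w$ is a transverse knot with $\slk =w-m$,
see~\cite{benn83}. Stabilising a transverse knot lowers $\slk$ by two. We
call a transverse knot {\bf primitive} if it is not a stabilisation. By
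Bennequin's inequality, every transverse knot is obtained from a
primitive one by finitely many stabilisations.

A {\bf word} is a sequence of integers $\ba =(a_1,\ldots ,a_h)$ of odd
length~$h$, considered up to cyclic permutation; indices are read
modulo~$h$. It is {\bf reduced} if $|a_i|\geq 2$ for all~$i$. With
$\Delta =\sigma_1\sigma_2\sigma_1$ we form the $3$--braid
\[ \beta_{\ba}=\Delta^{-1}\sigma_1^{a_1}\sigma_2^{a_2}\sigma_1^{a_3}\cdots
\sigma_1^{a_h}.\]
Put $m=(h+3)/2$, write $\Delta_m^2$ for the full twist on $m$ strands, and
let $T_{\ba}$ be the transverse closure of the $m$--braid
\[ B_{\ba}=\Delta_m^{-4}\prod_{j=1}^{h}
\bigl(\sigma_1^{a_{2j}+2}\sigma_2\cdots\sigma_{m-1}\bigr) .\]
Lemma~\ref{lem:model} below shows that $T_{\ba}$ is topologically isotopic
to the closure of~$\beta_{\ba}$. For a $3$--braid $\beta$, let
$W(\beta )$ be the set of reduced words $\ba$ for which $\beta_{\ba}$
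is conjugate to~$\beta$.

\begin{thm}
\label{thm:main}
Let $K$ be a knot type of braid index three, represented by a $3$--braid
$\beta$ of exponent sum~$w$.
\begin{itemize}
\item[(a)] The primitive transverse realisations of $K$ are precisely
$\widehat{\beta}$ and the knots $T_{\ba}$ with $\ba\in W(\beta )$.
If $\ba$ has length~$h$, then $\slk (T_{\ba})=w-h$.
\item[(b)] Every other transverse realisation of $K$ is an iterated
stabilisation of~$\widehat{\beta}$. In particular, stabilised realisations
are classified by their self-linking number.
\item[(c)] The knots in {\rm (a)} are pairwise not transversely
isotopic, with one exception: $T_{\ba}$ is transversely isotopic to
$\widehat{\beta}$ if $\ba$ has length three and has two equal entries or an
entry equal to~$2$.
\end{itemize}
\end{thm}

The proof is given in Section~\ref{section:proof}, after preparations in
Section~\ref{section:axes}. Words of length one give knots of braid index at
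most two, so they do not occur. For $h=3$ the braid $B_{\ba}$ is conjugate
to~$\beta_{(a_3,a_2,a_1)}$, which differs from $\beta_{\ba}$ by a negative
flype. In that case part (c) recovers \cite[Thm.~3]{bime08}, with the
exceptions found by Ko and Lee~\cite{kole99}.

\section{Transverse simplicity}
\label{section:simple}
The set $W(\beta )$ is finite and easy to list. According to
Murasugi~\cite{mura74}, a $3$--braid that closes to a knot is conjugate
either to a power of $\sigma_1\sigma_2$ or to
\begin{equation}
\label{eqn:normal}
\Delta^{2k}\sigma_1^{c_1}\sigma_2^{c_2}\cdots\sigma_1^{c_{2r-1}}
\sigma_2^{c_{2r}},
\end{equation}
where $r\geq 1$ and $c_i$ is positive for odd~$i$, negative for even~$i$.
Call a subset $I\subset\Z /2r$ {\bf admissible} if it contains no two
neighbours, and every $i$ with $|c_i|=1$ lies in $I$ or has a neighbour
in~$I$. Starting from $(c_1,\ldots ,c_{2r})$, do the following for each
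$i\in I$: subtract $\mathrm{sign}(c_i)$ from both neighbouring entries, and
replace $c_i$ by $|c_i|-1$ entries equal to $-2\,\mathrm{sign}(c_i)$. Denote
the resulting cyclic sequence by $\ba (I)$ and its length by~$h(I)$.
Thus
\[ h(I)=2r+\sum_{i\in I}(|c_i|-2)\geq r.\]
We also write $s(I)=\sum_{i\in I}c_i$.

\begin{prop}
\label{prop:words}
If $\beta$ is a power of $\sigma_1\sigma_2$, then $W(\beta )$ is empty. If
$\beta$ is as in~{\rm (\ref{eqn:normal})}, then $W(\beta )$ consists of the
words $\ba (I)$ with $I$ admissible and $s(I)=-2k-1$.
\end{prop}

Together with the following consequence of Theorem~\ref{thm:main}, this
decides transverse simplicity.

\begin{cor}
A knot type of braid index three is transversely simple if and only if every
word in $W(\beta )$ has length three and has two equal entries or an entry
equal to~$2$.\hfill\qed
\end{cor}

\begin{ex}
(1) The Perko knot is the closure of $\Delta^4\sigma_1\sigma_2^{-5}$. The only
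word is $(3,2,2,2,2)$. So besides the closed $3$--braid, which has $\slk =5$,
there is exactly one primitive realisation. It has $\slk=3$ and must be the
one found in~\cite{chng13}.

(2) For the alternating knot $8_{18}$, the closure of
$(\sigma_1\sigma_2^{-1})^4$, the only word is $(2,3,2,-2,-2)$. This knot has
two realisations with $\slk =-5$, and one for every other odd value
$\slk\leq -3$.

(3) For $(\sigma_1\sigma_2^{-1})^5$ the sum $s(I)$ is even or equal
to~$\pm 5$. The closure of this braid is therefore transversely simple.
\end{ex}

The behaviour in (3) is rare.

\begin{thm}
\label{thm:generic}
There is a constant $\lambda >1$ with the following property. Among the
products of $\ell$ letters $\sigma_1,\sigma_2^{-1}$ that close to a knot,
the proportion of those whose knot type has at least $\lambda^{\ell}$
distinct primitive transverse realisations with one and the same self-linking
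number tends to~$1$ as the even number $\ell$ tends to infinity.
\end{thm}

Proposition~\ref{prop:words} and Theorem~\ref{thm:generic} are proved in
Section~\ref{section:farey}.

\section{Legendrian axes}
\label{section:axes}
Contactomorphisms are understood to preserve coorientations. Every
contactomorphism of $(S^3,\xi_0)$ is contact isotopic to the
identity~\cite{elia92}, so we may classify transverse knots up to
contactomorphism.

An {\bf axis} for a knot $T$ is an oriented unknot $A\subset S^3\setminus T$
such that $T\sqcup A$ is topologically isotopic to a closed $3$--braid
together with its braid axis. The isotopy class of $A$ in $S^3\setminus T$
determines this $3$--braid up to conjugacy. Isotopies and (de)stabilisations
of an axis always take place in the complement of~$T$.

Let $T$ be transverse, and let $A$ be a Legendrian axis with $\tb (A)=-n$.
The complement $V$ of a standard neighbourhood of $A$ is a solid torus, and
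we take the ruling curves of $\partial V$ to be meridians of~$V$. Each of them
meets the dividing set in $2n$ points. Following the dividing curves once
around $V$ rotates these points through the angle $-2\pi /n$, that is, by two
places. We write $\tau$ for this rotation.

The manifold $V\setminus T$ fibres over the circle. A {\bf page} is a convex
meridian disc of $V$ in the isotopy class of the fibres, bounded by a ruling
curve, whose transverse contact vector field is positively tangent to $T$
near the three punctures. The dividing set of a page consists of $n$
{\bf chords}, and the punctures lie in the positive region. A region
bounded by a single chord is called an {\bf ear}; it is {\bf free} if it
contains no puncture. A page without free ears is {\bf pinned}.
On a pinned page all ears are positive, and every chord has punctures on
both sides.

For $n\geq 2$, a free ear gives a bypass for $\partial V$ disjoint
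from~$T$, and hence a destabilisation of~$A$, see~\cite[Lemma~4.4]{hond00}.
Every destabilisation $A'$ of $A$ arises in this way: extend a page for $A'$
by a convex annulus in the basic slice between the two standard
neighbourhoods.

\subsection*{Movies}
Consider a bypass attached to the positive side of a page, in the complement
of~$T$. We call it {\bf essential} if its attaching arc meets three different
chords. Otherwise a part of the arc and a part of a chord bound a half-disc
that does not contain the third point of intersection. Since $\xi_0$ is
tight, such a bypass becomes trivial when the punctures are forgotten. There
are three possibilities.
\begin{itemize}
\item The half-disc can be chosen without punctures. Then the bypass is
{\bf trivial} in the complement of $T$ as well.
\item The half-disc contains punctures, and the arc ends on a second chord.
Then the bypass carries these punctures along the arc, across a negative
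region, into the positive region behind that chord. We call this
a {\bf jump}.
\item The half-disc contains punctures, the arc meets only one chord, and the
bypass is not trivial. We call this a {\bf loop}, and say again that it
carries the punctures in the half-disc.
\end{itemize}

A {\bf movie} for $(T,A)$ is a cyclic sequence of disjoint pages cutting $V$
into slabs, each of which is a bypass attachment or a product, with $T$
vertical. Products count as trivial slabs. If two consecutive bypasses have
disjoint attaching arcs on the first of the three pages involved, they can be
attached in the opposite order. This {\bf commutation} changes only the
middle page.

\begin{lem}
\label{lem:movies}
{\rm (i)} Any finite family of disjoint pages is part of a movie.

{\rm (ii)} The dividing sets and attaching arcs of a movie, together with
the return map of the punctured disc, determine $(T,A)$ up to
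contactomorphism.

{\rm (iii)} Any two movies for $(T,A)$ have refinements that are related, up
to contactomorphism, by commutations and by inserting or deleting trivial
slabs.
\end{lem}

\begin{proof}
Part (ii) follows from Giroux flexibility and the uniqueness of a bypass
attachment along a given arc. For the other parts we use two facts about
convex surfaces $\Sigma$ with Legendrian boundary. The first is isotopy
discretisation~\cite{hond02}: isotopic convex surfaces are joined by a chain
of convex surfaces in which neighbours are disjoint, and a contact structure
on $\Sigma\times [0,1]$, convex along the ends and invariant along the sides,
is a composition of bypass attachments. The second is the theorem of Bin
Tian, see \cite[Section~2.2.8]{hoti22}: two such compositions that give
isotopic contact structures are related by commutations and by inserting or
deleting trivial slabs.

Given finitely many disjoint pages, we may assume after Legendrian
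realisation that they meet a standard neighbourhood $N\supset T$ of some
Legendrian approximation $L$ of $T$ in convex meridian discs. This remains
true for the negative stabilisations of~$L$, and any two approximations have a
common negative stabilisation~\cite[Thm.~2.10]{etho01}. So one $L$ serves for
two given movies. Apply the two facts to the pages with $N$ removed, and
then glue $N$ back in. This proves~(i), and it proves (iii) for movies that
share a page. In general, join a page of one movie to a page of the other by
a chain as above, and extend each pair of neighbours to a movie.
\end{proof}

Part (i) holds in the same way for a slab $D\times [0,1]$ containing any number
of transverse arcs that form a braid topologically.

\begin{lem}
\label{lem:loop}
{\rm (i)} Unknotted transverse arcs in a tight ball with convex boundary,
entering through the negative and leaving through the positive region with
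given ends, are classified up to contactomorphism by their relative
self-linking number.

{\rm (ii)} Up to a braid in the positive region, a loop stabilises
once each strand that it carries.
\end{lem}

\begin{proof}
The dividing circle of the ball separates the two ends of the arc. So the ball
can be identified with an invariant slab $D\times [0,1]$, where $D$ has one
chord and one puncture. On this disc there is a single isotopy class of
attaching arcs for loops, and all other bypasses are trivial. Hence every
unknotted arc is a power of the arc $\gamma$ given by one loop. In particular,
the once stabilised vertical arc is $\gamma^j$ for some $j\geq 0$. The relative
self-linking number is additive and even, so $j=1$. This proves~(i), and it
proves (ii) for a single strand, since a loop is supported in a disc that
meets the dividing set in one arc.

A loop that carries several strands gives parallel copies of~$\gamma$. Up to
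full twists, which are braids in the positive region, this is the transverse
push-off of the parallel Legendrian copies of a front with one zigzag.
Insert a positive half twist next to each of the two groups of cusps.
Legendrian Reidemeister moves then turn each group into nested cusps without
crossings, and what remains are disjoint strands with one zigzag each.
\end{proof}

\subsection*{A model for $n=2$}
In polar coordinates $z_j=r_je^{i\theta_j}$ on $S^3\subset\C^2$ we have
$\xi_0=\ker (r_1^2\, d\theta_1+r_2^2\, d\theta_2)$. The contact vector field
$X=\partial_{\theta_1}-2\partial_{\theta_2}$ defines a Seifert fibration with
one multiple fibre $C=\{ z_1=0\}$, of order two. The other orbits are
parametrised by $\zeta =z_2e^{2i\theta_1}$. They are positively transverse for
$|\zeta |^2<1/3$ and negatively transverse for $|\zeta |^2>1/3$. The orbit
$A_0=\{\zeta =-1/\sqrt{3}\}$ is a Legendrian unknot with $\tb =-2$.

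The complement $V_0$ of an invariant standard neighbourhood of $A_0$ is swept
out by the translates of a meridian disc $D$ transverse to~$X$. The return time
is~$\pi$, and the return map is the rotation through~$-\pi$. The disc $D$
covers the orbit space twice, so it has two positive ears separated by a
negative strip. The orbit $U=\{ z_2=0\}$ passes once through each ear.

Fix a small $\varepsilon >0$. An {\bf excursion} is an arc with ends on the
orbit $\{\zeta =\varepsilon\}$ along which $\theta_2$ is constant and
$\theta_1$ increases strictly by~$\pi$, while $r_2$ rises quickly to a value
near~$1$, stays there, and falls quickly back at the end. An excursion is
positively transverse. It is close to an arc of a great circle through~$C$,
which we may take to lie in a translate of~$D$, where it joins the two ears.

Given a word $\ba$ of length~$h$, form a closed curve from $h$ excursions,
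joined by segments of $\{\zeta =\varepsilon\}$ of $\theta_1$--length $\pi /h$.
Add~$U$, and replace the $i$th segment and the adjacent piece of $U$ by a
$2$--braid with $a_i$ half twists. Call the resulting transverse
link~$T'_{\ba}$. In $V_0$ it is topologically the closure of~$\beta_{\ba}$:
one strand passes back and forth between the two ears, and the return map
contributes the factor~$\Delta^{-1}$.

\begin{lem}
\label{lem:model}
$T'_{\ba}$ is transversely isotopic to~$T_{\ba}$, and its self-linking number
is $w-h$, where $w$ is the exponent sum of~$\beta_{\ba}$.
\end{lem}

\begin{proof}
The function $\theta_1$ increases along~$T'_{\ba}$, and shrinking $r_2$
preserves transversality. So $T'_{\ba}$ is the transverse closure of the braid
that one sees in the $z_2$--plane. This has one central strand and
$q=(h+1)/2$ outer strands arranged around it. The $i$th segment is centred at
$\theta_1=i(\pi +\pi /h)$, which for $i=2j$ is $2\pi j/h$ modulo~$2\pi$. The
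twists therefore occur in the order $a_2,a_4,\ldots ,a_{2h}$. Each takes place
along the radius from the central strand to an outer one, and successive
twists use successive outer strands in clockwise order. The outer strands keep
their cyclic order, and they move clockwise by $2\pi /h$ along each segment,
that is, by $2\pi$ in total.

The anticlockwise rotation of the outer strands by one place is
$\rho =\sigma_1^2\sigma_2\cdots\sigma_q$, where $\sigma_1$ is the half twist
along the first radius, and $\rho^q=\Delta_m^2$. So the braid is
\[ \Bigl(\prod_{j=1}^h\sigma_1^{a_{2j}}\rho\Bigr)\rho^{-h-1}=B_{\ba}.\]
Its exponent sum is $\sum a_i-m$, whence $\slk =\sum a_i-2m=w-h$.
\end{proof}

From now on we identify $T_{\ba}$ with~$T'_{\ba}$. In a sequence of slabs whose
pages have two chords and positive ears, define the {\bf weight} of a strand
as the number of jumps plus twice the number of loops that carry it.

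\begin{lem}
\label{lem:weight}
A jump of one strand is an excursion. Followed by the jump back along the same
arc, it is a stabilisation. The weight of a strand between two pages does not
depend on the decomposition into slabs.
\end{lem}

\begin{proof}
It suffices to consider a single strand. If we omit $U$ in the construction
above, one excursion closes up to the $1$--braid, with $\slk =-1$. Three
excursions close up to the $2$--braid~$\sigma_1^{-1}$, with $\slk =-3$. By
Bennequin's inequality and Lemma~\ref{lem:loop}~(i), an excursion is not
stabilised, and two consecutive excursions make one stabilisation. A jump is
therefore an excursion stabilised $j\geq 0$ times, where by symmetry $j$ does
not depend on its direction. On the other hand, an excursion is a
composition of loops and at least one jump. This forces $j=0$. The weight
is now seen to be determined by the relative self-linking number of the strand.
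\end{proof}

Suppose that $n=2$, and that a movie has only pinned pages and no loops. Then
every jump carries one puncture out of the ear that contains two. The return
map exchanges the ears, so the number $h$ of jumps is odd. Let $a_i$ be the
number of half twists, in the twice punctured ear, between the arc along which
the $i$th jump arrives and the arc along which the next one leaves. We say
that the movie is {\bf of type~$\ba$}. By Lemma~\ref{lem:weight}, the pair
$(T_{\ba},A_0)$ has a movie of type~$\ba$; by Lemma~\ref{lem:movies}~(ii) it
is the only such pair.

\section{Proof of Theorem~\ref{thm:main}}
\label{section:proof}
Throughout this section $T$ is a transverse knot whose knot type has
braid index three, and $A$ is a Legendrian axis with $\tb (A)=-n$.

\begin{lem}
\label{lem:four}
A bypass between two pinned pages is not essential.
\end{lem}

\begin{proof}
Remove a disc neighbourhood of the attaching arc of an essential bypass. The
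six remaining halves of the three chords cut the page into six sectors. Before
the attachment, two opposite sectors are cut off by chords. Afterwards this
holds for another pair of opposite sectors. If both pages were pinned, we
would need four punctures.
\end{proof}

\begin{lem}
\label{lem:key}
Let $n\geq 3$. Then every movie contains a page with a free ear. If there is
only one such page, it cannot be the middle page of a commutation.
\end{lem}

\begin{proof}
Suppose that all pages are pinned, except possibly for the middle page of a
commutation. By Lemma~\ref{lem:four}, the chord diagram (with the punctures
forgotten) does not change outside the two commuting slabs. So either it is a
constant diagram $\Gamma =\tau\Gamma$, or these two slabs lead from a pinned
diagram $\Gamma$ to a rotated copy $\Gamma'=\tau^{\pm 1}\Gamma$. In the first
case we put $\Gamma'=\tau\Gamma$.

\vspace{2mm}

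{\bf Case 1:} All positive regions of $\Gamma$ are ears. Then $n=3$, with one
puncture in each ear, and no attaching arc meets three different chords. There
are no jumps between pinned pages. If a page with a free ear is present, it is
created by a jump from one ear into a second, and the next bypass must be a
jump from the second ear back into the first. The third ear is not involved.
Hence the $3$--braid is conjugate to $\sigma_1^j(\sigma_1\sigma_2)^{-1}$ for
some~$j$, and its closure has braid index at most two. This is a contradiction.

\vspace{2mm}

{\bf Case 2:} Some positive region $Y$ of $\Gamma$ is not an ear. Number the
positive intervals of the boundary circle by $\Z /n$, and let
$\Lambda ,\Lambda'\subset\Z /n$ be the sets of those that belong to ears of
$\Gamma$ and~$\Gamma'$, so $\Lambda'=\Lambda\pm 1$. The region $Y$ has at
least two chords. Behind each of them there is an ear, and these ears are
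separated from one another by boundary intervals of~$Y$. So $\Lambda$ consists
of at least two runs of consecutive elements, and therefore
\[ |\Lambda\setminus\Lambda'|\geq 2\;\;\mbox{\rm and}\;\;
|\Lambda\cup\Lambda'|\geq 4.\]
The chords of $Y$ do not cut off ears, since all ears are positive. A chord
that does not cut off an ear crosses its image under~$\tau^{\pm 1}$, so it
cannot belong to both $\Gamma$ and~$\Gamma'$. Counting also the chords of the
ears in $\Lambda\setminus\Lambda'$, we find at least four chords of $\Gamma$
that are not in~$\Gamma'$.

In particular $\Gamma\neq\Gamma'$. A bypass changes at most three chords, so
both commuting bypasses are essential, in whichever order they are attached.
Thus each of the two attaching arcs meets three different chords of~$\Gamma$,
and neither enters an ear of~$\Gamma$. For $i\in\Lambda$, a puncture in the
$i$th ear of $\Gamma$ is then still joined to the $i$th boundary interval
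inside the positive region of~$\Gamma'$. It cannot lie in an ear of $\Gamma'$
with a different number. Since $\Gamma'$ is pinned, there are at least
$|\Lambda\cup\Lambda'|\geq 4$ punctures, which is again a contradiction.
\end{proof}

\begin{prop}
\label{prop:exist}
Let $A$ have maximal Thurston-Bennequin invariant in its isotopy class of axes,
and let $\beta$ be the corresponding $3$--braid. If $n=1$, then $T$ is
$\widehat{\beta}$ or an iterated stabilisation of it, with $A$ isotopic to the
braid axis. If $n\geq 2$ and $T$ is primitive, then $(T,A)$ is contactomorphic
to $(T_{\ba},A_0)$ for some $\ba\in W(\beta )$.
\end{prop}

\begin{proof}
For $n=1$ all bypasses are trivial or loops. By Lemma~\ref{lem:loop} we can
remove the loops by destabilising~$T$ in~$V$. What is left is the movie of
$\widehat{\beta}$, placed in a thin neighbourhood of the positive transverse
push-off of the Legendrian core of~$V$.

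For $n\geq 2$ all pages are pinned, since $A$ does not destabilise. So $n=2$ by
Lemma~\ref{lem:key}. As $T$ is primitive there are no loops, and a movie is of
some type~$\ba$. Lemma~\ref{lem:weight} excludes $a_i=0$. If $a_i=\pm 1$, two
consecutive jumps carry different punctures across the negative strip along
disjoint arcs and in opposite directions. Commuting them produces a page with
all three punctures in one ear, which is not pinned. So $\ba$ is reduced.
\end{proof}

It remains to see that the axis $A_0$ cannot be improved, even if one first
stabilises it. For this we need to compare different destabilisations.

\begin{lem}
\label{lem:diamond}
Let $n\geq 3$, and let $A',A''$ be the destabilisations of $A$ given by free
ears on two disjoint pages. Then $A'$ and $A''$ are Legendrian isotopic, or
they have a common destabilisation.
\end{lem}

\begin{proof}
Attach the first bypass to $\partial V$. The ruling curve that carries the
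second attaching arc meets the new dividing set in $2n$ points, two more than
the minimum in its isotopy class. So it forms two adjacent bigons with the
dividing set, with three consecutive points as corners. If the second arc
contains a side of one of these bigons, the second bypass is trivial, because
$\xi_0$ is tight. Otherwise, as $2n\geq 6$, the arc is disjoint from one of
the bigons. After removing that bigon, it lies on a longitude of $A'$ that
meets the dividing set minimally, so the second bypass destabilises~$A'$.

In both cases, attaching the two bypasses gives a standard neighbourhood of an
axis $A^*$ with $\tb (A^*)\in\{ 1-n,2-n\}$, in which $A'$ and $A''$ are
topologically cores. By the classification of Legendrian torus knots in
$J^1(S^1)$, see~\cite{dige07}, a Legendrian core is isotopic to $A^*$ or to a
stabilisation of it.
\end{proof}

\begin{prop}
\label{prop:rigid}
Let $\ba$ be a reduced word such that $T_{\ba}$ is a knot of braid index three.
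Then the pair $(T_{\ba},A_0)$ determines~$\ba$. Up to a contactomorphism
preserving~$T_{\ba}$, every Legendrian axis topologically isotopic to $A_0$ is
$A_0$ or an iterated stabilisation of~$A_0$.
\end{prop}

\begin{proof}
(i) We show that the operations in Lemma~\ref{lem:movies}~(iii) turn a movie of
type $\ba$ into a movie of type~$\ba$. By Lemma~\ref{lem:weight}, any
decomposition of a slab of total weight at most one consists of trivial slabs
and at most one jump of a single puncture. This takes care of refinements, and
of commutations that involve a trivial slab. So it suffices to show that two
consecutive jumps cannot be commuted.

Suppose they have disjoint attaching arcs $\alpha ,\alpha'$ on a page with
punctures $x,z$ in the left ear and $y$ in the right one, where $\alpha$
carries~$z$. Let $a_i$ be the corresponding entry of~$\ba$. Notice that the
dividing set is determined by an arc in the right ear from $y$ to the boundary,
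and that $a_i=0$ if the dividing sets before and after the two jumps are
isotopic.

If $\alpha'$ does not enter the right ear, such an arc survives both
attachments, so $a_i=0$. If $\alpha'$, attached first, is trivial or a loop,
then the remaining bypass does not change the number of punctures in either ear
and is not a jump. The dividing set is unchanged by both, and again $a_i=0$.
So $\alpha'$, attached first, is a jump of~$y$. If $\alpha'$ ended on the
half-disc of~$\alpha$, it would meet only one chord after the attachment
of~$\alpha$. Otherwise, if $\alpha$ ended on the half-disc of~$\alpha'$, then
$\alpha'$ would carry both $y$ and $z$ when attached second. Neither is the
case. Hence $y$ and $z$ cross the negative strip along disjoint arcs, which
means that $a_i=\pm 1$. All these possibilities contradict $|a_i|\geq 2$.

It follows that $\ba$ is an invariant of the pair, and that every page for
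$A_0$ is pinned. In particular, $A_0$ has no destabilisation.

(ii) Call an axis {\em good} if, up to a contactomorphism
preserving~$T_{\ba}$, it is $A_0$ or an iterated stabilisation of it. We show by
induction on $n$ that every destabilisation of a good axis $A$ is good. For
$n=2$ there is nothing to prove, by~(i).

Let $n\geq 3$. Call a free ear good if it gives a good destabilisation; at least
one page has such an ear. By Lemma~\ref{lem:diamond} and the inductive
assumption, if one of two free ears on disjoint pages is good, so is the other.
The same holds for two ears on one page, as we see by taking a parallel copy.
Every movie contains a free ear by Lemma~\ref{lem:key}, so either all its free
ears are good, or none is.

Which alternative holds is not affected by refinements, or by inserting and
deleting trivial slabs. Nor is it affected by a commutation, since by
Lemma~\ref{lem:key} some page with a free ear is left unchanged.
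Lemma~\ref{lem:movies} now shows that all free ears on all pages are good.
This completes the induction.

Two topologically isotopic Legendrian knots in any contact $3$--manifold have a
common stabilisation~\cite[Thm.~4.1]{dige09}. Applied in $S^3\setminus T_{\ba}$,
this shows that every Legendrian axis isotopic to $A_0$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (a) and (b)]
By Proposition~\ref{prop:exist}, the list in (a) contains all primitive
realisations. Their self-linking numbers were computed in
Lemma~\ref{lem:model}. Since $h\geq 3$, the maximum is attained
by~$\widehat{\beta}$, which is therefore primitive.

We may stabilise the knot $T_{\ba}$ on a strand that is alone in its ear. By
Lemma~\ref{lem:weight} this amounts to a jump out of that ear and back, and the
page in between has a free ear. So the stabilisation of $T_{\ba}$ has an axis
with $\tb =-1$ in the isotopy class of~$A_0$, and by
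Proposition~\ref{prop:exist} it is an iterated stabilisation
of~$\widehat{\beta}$. This proves~(b).

The argument applies to any isotopy class of axes, and such classes are not
affected by stabilising the knot. Hence for a stabilised realisation of~$K$,
every isotopy class contains an axis with $\tb =-1$.
Proposition~\ref{prop:rigid} then shows that $T_{\ba}$ is primitive.
\end{proof}

For part (c) we have to allow for transverse isotopies that change the isotopy
class of the axis. An isotopy from a knot $B$ to a knot $B'$ induces an isotopy
class of diffeomorphisms $(S^3,B)\rightarrow (S^3,B')$. A closed braid is
transverse both to $\xi_0$ and to its mirror image~$\overline{\xi}_0$.

\begin{thm}[Dynnikov--Prasolov]
\label{thm:DP}
Let $B,B'$ be closed braids. If a class of diffeomorphisms
$(S^3,B)\rightarrow (S^3,B')$ is induced by a transverse isotopy for~$\xi_0$,
and also by one for~$\overline{\xi}_0$, then it is induced by braid isotopies
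and exchange moves.\hfill\qed
\end{thm}

\begin{rem}
In \cite[Section~4]{dypr26} this is formulated for rectangular diagrams: a
transformation that can be carried out without (de)stabilisations of type~I,
and also without those of type~II, is a composition of exchange moves. These
two conditions mean that it is induced by a Legendrian isotopy for each of the
two contact structures. To obtain the form above, represent $B$ and $B'$ by
diagrams, and apply sufficiently many stabilisations of the two oriented types
that leave the braid unchanged. These are the negative stabilisations of the two
Legendrian approximations. An exchange move of diagrams induces a braid isotopy
or an exchange move of braids. See \cite{ngth09} and \cite{dypr13} for this
dictionary.
\end{rem}

A $3$--braid admits an exchange move only if it is conjugate to some
$\sigma_1^p\sigma_2\sigma_1^q\sigma_2^{-1}$, and hence to
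$\sigma_1^p\sigma_2^q$. Write $\overline{\beta}$ for the mirror image
of~$\beta$. The following lemma will be proved in the next section.

\begin{lem}
\label{lem:short}
Suppose that $\beta$ closes to a knot of braid index three, and that
$W(\beta )$ is not empty. Then $\beta$ admits no exchange move. If
$W(\beta )$ or $W(\overline{\beta})$ contains a word of length three, then
$W(\beta )$ consists of a single word, and this has length three. In the second
of these cases it has an entry equal to~$2$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main} (c)]
Let $\beta'$ be any $3$--braid representing~$K$, and
$\phi\co (S^3,\widehat{\beta})\rightarrow (S^3,\widehat{\beta}')$ a
diffeomorphism preserving all orientations. We claim that if $W(\beta )$
contains no word of length three, then $\phi$ is induced by a transverse
isotopy for~$\xi_0$. Indeed, $\widehat{\beta}'$ has maximal self-linking
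number by~(a). Apply Proposition~\ref{prop:exist} to $\widehat{\beta}'$ and the
image under $\phi$ of the braid axis of~$\widehat{\beta}$. We must be in the
case $n=1$, so there is a contactomorphism $\psi$ sending $\widehat{\beta}$
to~$\widehat{\beta}'$ such that $\psi^{-1}\phi$ preserves the braid axis up to
isotopy. Then $\psi^{-1}\phi$ can be made to preserve the fibration of the
complement as well, so it is induced by a braid isotopy. This proves the claim.
Likewise, $\phi$ is induced by a transverse isotopy for $\overline{\xi}_0$ if
$W(\overline{\beta})$ contains no word of length three.

\vspace{2mm}

{\bf Case 1:} $W(\beta )$ contains a word of length at least five. By
Lemma~\ref{lem:short}, neither $W(\beta )$ nor $W(\overline{\beta})$ contains
a word of length three, and there are no exchange moves. By
Theorem~\ref{thm:DP}, every $\phi$ as above is induced by a braid isotopy. In
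other words, a knot of type $K$ has only one isotopy class of axes.
Proposition~\ref{prop:rigid} now implies that $T_{\ba}$ determines~$\ba$. The
self-linking number distinguishes $T_{\ba}$ from~$\widehat{\beta}$.

\vspace{2mm}

{\bf Case 2:} $W(\beta )$ contains a word $\ba =(a_1,a_2,a_3)$. This is the only
word, by Lemma~\ref{lem:short}, and $T_{\ba}$ is the closure of
$\beta'=\beta_{(a_3,a_2,a_1)}$. If two entries agree, then $\beta'$ is conjugate
to~$\beta$. If $a_2=2$, say, the identity
$\sigma_1\sigma_2^2\sigma_1=\Delta^2\sigma_2^{-2}$ shows that $\beta$ and
$\beta'$ are conjugate to
\[ \sigma_1^{a_1}\sigma_2^{-2}\sigma_1^{a_3}\sigma_2\;\;\mbox{\rm and}\;\;
\sigma_1^{a_3}\sigma_2^{-2}\sigma_1^{a_1}\sigma_2.\]
These differ by a positive flype, which is a transverse isotopy~\cite{bime06b}.

In the remaining case $W(\overline{\beta})$ contains no word of length three.
A transverse isotopy from $\widehat{\beta}$ to $\widehat{\beta}'$ would thus
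satisfy the assumptions of Theorem~\ref{thm:DP}, and $\beta'$ would be conjugate
to~$\beta$. But then $(a_3,a_2,a_1)$ would be a second word in~$W(\beta )$.
\end{proof}

\begin{rem}
The restriction to three strands is essential in Lemmas \ref{lem:four}
and~\ref{lem:key}, both of which end by exhibiting four punctures.
\end{rem}

\section{Edge paths in the Farey tessellation}
\label{section:farey}
The quotient of the $3$--braid group by its centre $\langle\Delta^2\rangle$ is
$\mathrm{PSL}_2(\Z )$, which acts on the Farey tessellation. There is an edge
whose ends are fixed by $\sigma_1$ and~$\sigma_2$, respectively, and exchanged
by~$\Delta$.

\begin{proof}[Proof of Proposition~\ref{prop:words}]
Suppose $\beta$ is conjugate to
$\Delta^e\sigma_1^{a_1}\sigma_2^{a_2}\cdots$, with $h$ alternating factors and
$e\equiv h$ mod~$2$. This expression defines a $\beta$--invariant bi-infinite
edge path, which at its $i$th vertex turns across $|a_i|$ triangles, on the
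side given by the sign of~$a_i$. Conversely, the path determines the~$a_i$, and
the exponent sum then determines~$e$. The condition $|a_i|\geq 2$ says that the
path is minimal in the sense of Floyd and Hatcher~\cite{flha82}. A minimal path
is embedded, so it cannot be translated by an element of finite order. This
deals with the powers of~$\sigma_1\sigma_2$.

The expression (\ref{eqn:normal}) gives a zigzag path with a fan of $|c_i|$
triangles at its $i$th vertex. These fans form a strip, which contains every
minimal invariant path~\cite{flha82}. Each edge of the zigzag separates the two
ends of the strip. So the vertices of the zigzag omitted by a minimal path form
a set $I$ without neighbours, and the path passes an omitted vertex along the
rim of its fan. The identity
\[ \sigma_2\sigma_1^c\sigma_2=(\Delta\sigma_2^{-2})^{c-1}\Delta ,
\;\;\; c\geq 1,\]
and its mirror image show that this path has turning numbers $\ba (I)$, and that
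$e=2k+s(I)$. It is minimal exactly if $I$ is admissible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Let $\ba (J)$ be any word in $W(\beta )$. A word of length three in $W(\beta )$
or in $W(\overline{\beta})$ is a minimal path with $e=-1$ or $e=1$,
respectively. An expression $\sigma_1^p\sigma_2^q$, where $|p|,|q|\geq 2$ because
of the braid index, is a minimal path with $e=0$. So in these three situations we
have an admissible set $I$ with $h(I)\leq 3$, and $d:=s(I)-s(J)$ equals $0$, $2$
or~$1$, respectively. In particular $r\leq 3$. It suffices to show that either
$I=J$, or else $d=2$ and $\ba (J)$ has length three and an entry~$2$.

If $r=1$, then $J=\{ j\}$ with $|c_j|=h(J)\geq 3$, and $I\neq J$ would give
$|d|\geq 3$.

If $r=3$, then $I$ consists of three indices of the same parity, all with
$|c_i|=1$. Any other admissible set contains an index of the other parity, and
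hence at most one element of~$I$. Again $I\neq J$ would give $|d|\geq 3$.

If $r=2$, the indices in an admissible set all have the same parity, and $I$
contains some $i$ with $|c_i|=1$. The set $J$ is not empty, since $s(J)$ is
odd. If $I$ and $J$ are of opposite parity, then $s(I)=1$ and $s(J)=-1$. So
$h(J)=3$, and $c_i=1$ becomes an entry $2$ of~$\ba (J)$. If they are of the
same parity, then $i\in J$ by admissibility. Unless $I=J$, the two sets are
$\{ i\}$ and $\{ i,i+2\}$. Admissibility of the first gives
$|d|=|c_{i+2}|\geq 2$, so $d=2$ and $h(J)=3$. Either $c_{i+2}=2$ and
$J=\{ i\}$, or $c_{i+2}=-2$ and $J=\{ i,i+2\}$. In both cases $\ba (J)$ has an
entry~$2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Choose the $\ell$ letters independently and uniformly. The probability of
obtaining a knot tends to~$2/3$, so we may disregard this condition. The braid
has the form (\ref{eqn:normal}) with $k=0$, up to a cyclic permutation. For a
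suitable $\delta >0$, the following hold with probability tending to~$1$:
\begin{itemize}
\item all $|c_i|$ are $O(\log\ell )$;
\item in every initial segment, the numbers of the two letters differ by at
most~$\ell^{2/3}$;
\item each of the four patterns $\pm (1,-1,1)$, $\pm (1,-2,1)$ occurs as
$(c_i,c_{i+1},c_{i+2})$ at least $\delta\ell$ times in the first third of the
braid, and likewise in the last third, at places more than six indices away
from each other and from the ends.
\end{itemize}
Then $r$ is large, and the closure has braid index three by~\cite{bime93}.

A subset of $\Z /2r$ whose consecutive elements have distance two or three is
admissible. For odd $t$, this applies to
\[ I_t=\{ 1,3,\ldots ,t\}\cup\{ t+3,t+5,\ldots ,2r-2\} .\]
As $t$ increases, $s(I_t)$ rises from about $-\ell /2$ to about $\ell /2$ in steps
of size $O(\log\ell )$. Choose $t$ with $|s(I_t)+1|=O(\log\ell )$; this $t$ lies in
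the middle third.

At an occurrence of $(1,-1,1)$ or $(1,-2,1)$ in the first third, we may replace
$i,i+2\in I_t$ by $i+1$. This preserves admissibility and lowers $s$ by $3$
or~$4$. The opposite patterns in the last third allow us to raise $s$ by $3$
or~$4$. With $O(\log\ell )$ such changes we reach $s=-1$. For large $\ell$ there
remain $p\geq\delta\ell /2$ places for lowering by~$3$, and $p$ places for raising
by~$3$. Using equally many of each kind, we obtain $\binom{2p}{p}\geq 2^p$
admissible sets with $s=-1$.

The word $\ba (I)$ determines the edge path up to the action of
$\mathrm{PSL}_2(\Z )$, and hence $I$ up to a cyclic symmetry
of~$(c_1,\ldots ,c_{2r})$. So these sets give at least $2^p/\ell$ different words,
all of length between $5$ and~$\ell$. By Theorem~\ref{thm:main}, at least
$2^p/\ell^2$ of the corresponding knots $T_{\ba}$ are primitive, distinct, and of
the same self-linking number.
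\end{proof}

\end{document}
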